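\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
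\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\sVec}{\operatorname{sVec}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\op}{\mathrm{op}}

\title[Weakly group-theoretical quasi-Hopf algebras]{Unitarity, finite braid images, and weakly group-theoretical quasi-Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16T05, 18M20, 20F36}
\keywords{quasi-Hopf algebra, fusion category, Property F, Kac algebra, \'etale algebra}

\begin{document}

\begin{abstract}
We prove that a complex fusion category is weakly group-theoretical if and only if all its Galois conjugates are unitarizable, and that a braided fusion category is weakly group-theoretical if and only if its braid group representations have finite image. This settles one implication of the Property~F conjecture and shows that the other is equivalent to a question of Etingof, Nikshych and Ostrik. It follows that every finite-dimensional Kac algebra defined over $\mathbb{Q}$ is weakly group-theoretical and satisfies Kaplansky's sixth conjecture. The proof computes the stable homology of braid groups in degrees zero and one in terms of \'etale algebras. For a simple braided fusion category that is neither pointed nor symmetric, this yields Zariski density and integrality of braid group representations.
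\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

Let $\cC$ be a fusion category over $\CC$, for instance the representation category of a semisimple quasi-Hopf algebra. It is \emph{weakly group-theoretical} if it is Morita equivalent to a category obtained from $\Vect$ by successive extensions graded by finite groups~\cite{ENO11}. We characterize this property in two ways that mention no grading. One concerns unitary structures, and the other concerns braid groups.

A braided fusion category has \emph{Property~F} if the braid group $\Br_n$ acts on $X^{\otimes n}$ through a finite group, for every object $X$ and every $n$. Naidu and Rowell conjectured that this happens exactly for the weakly integral categories, those of integer Frobenius--Perron dimension~\cite{NR11}. Finiteness was proved for group-theoretical categories in~\cite{ERW08} and for weakly group-theoretical ones in~\cite{GN21}. Weakly group-theoretical categories are also unitarizable~\cite{GHR13}. Our main result, Theorem~\ref{thm:Main}, gives both converses:
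\begin{align*}
\cC\text{ is weakly group-theoretical}
&\iff \text{all Galois conjugates of $\cC$ are unitarizable}\\
&\iff \text{the center $\cZ(\cC)$ has Property~F}.
\end{align*}
If $\cC$ is braided, these conditions are also equivalent to Property~F for $\cC$ itself.

In particular, Property~F implies weak integrality (Corollary~\ref{cor:PropF}). We do not prove the opposite implication. We show that it is equivalent to two other open statements: that weakly integral fusion categories are weakly group-theoretical~\cite[Question~2]{ENO11}, and that they are unitarizable (Corollary~\ref{cor:Equiv}). For Hopf algebras, a positive answer to Andruskiewitsch's question whether every semisimple complex Hopf algebra is a Kac algebra~\cite{An02} would therefore imply Kaplansky's sixth conjecture. For Kac algebras defined over $\mathbb{Q}$ we obtain that conjecture unconditionally (Corollary~\ref{cor:Kac}).

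A minimal counterexample to the main theorem has essentially no fusion subcategories; we call such a category \emph{almost simple}. Corollary~\ref{cor:Dense} describes its braid group representations when there are many strands of every color. Each irreducible summand of dimension at least $7$ has image whose Zariski closure contains a special linear, special orthogonal or symplectic group. Each irreducible summand is also cohomologically rigid, and hence defined over a ring of algebraic integers. An integral representation cannot be infinite if all its Galois conjugates are unitary, and this gives the contradiction.

Both properties come from the braided symmetric algebra $S$ of an object. We prove that $S$ is finite over its ring of invariants and determine its completions. Theorem~\ref{thm:Stable} then expresses the stable homology of braid groups in degrees $0$ and $1$ through the \'etale quotients of $S$. A Goursat argument lists the relevant \'etale algebras in a product of almost simple categories (Proposition~\ref{prop:Pairs}).

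Infinite images and density were previously obtained for particular families, notably by Jones~\cite{Jo86}, Freedman, Larsen and Wang~\cite{FLW02}, and Larsen, Rowell and Wang~\cite{LRW05}. Godfard proved rigidity of Fibonacci representations~\cite{Go22} and semisimplicity of braid group representations in general~\cite{Go25}. The algebra $S$ is modelled on the ring of components of Hurwitz spaces, studied by Conway and Parker (see~\cite{FV91}) and by Ellenberg, Venkatesh and Westerland~\cite{EVW16}. Theorem~\ref{thm:Stable} is a low-degree analogue of the stable homology computations of Landesman and Levy~\cite{LL24}. A link between mapping class group invariants and \'etale algebras is expected in physics~\cite{DS24}. We also use a counting idea of Deligne~\cite{De02}, a complex of the kind introduced by Lebed~\cite{Le13}, and theorems of Guralnick--Tiep, Esnault--Groechenig and Coulembier--Stroi\'nski--Tubbenhauer recalled below. Through the first of these, our results depend on the classification of finite simple groups.

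Our starting point was the classification, by Calder\'on and Galindo, of the quotients of a quasi-Hopf algebra graded by a group~\cite{CG26}, together with its categorical counterpart~\cite{GJ25}. Those results take the group as given. The main theorem says when a semisimple quasi-Hopf algebra is built from groups in the first place, and Corollary~\ref{cor:Quot} applies it to algebras without quotients.

Section~\ref{sec:Prelim} collects the results we quote. Section~\ref{sec:Sym} studies braided symmetric algebras and their homology. Section~\ref{sec:Etale} classifies \'etale algebras in products. Section~\ref{sec:Main} proves density, integrality and the main theorem, and Section~\ref{sec:Apps} contains the applications.

\section{Preliminaries and notation}\label{sec:Prelim}

All categories are linear over $\CC$. We write $d(-)$ for the Frobenius--Perron dimension of an object or a category, $\Irr$ for the set of simple objects, and $c$ for the braiding. The Galois conjugates of $\cC$ are its base changes along the field automorphisms of $\CC$.

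\subsection{Braided fusion categories}

For a fusion subcategory $\cD$ of a braided fusion category $\cB$, let $\cD'$ be its centralizer. Thus $\cB'$ is the M\"uger center, and $\cB$ is nondegenerate if $\cB'=\Vect$. We use the following facts.

\begin{enumerate}[label=\textup{(B\arabic*)}]
\item\label{B:wgt} The class of weakly group-theoretical categories contains the pointed ones. It is closed under graded extensions, equivariantizations, Deligne products, centers, subcategories and images under tensor functors~\cite[Prop.~4.1]{ENO11}.
\item\label{B:cent} One has $\cD''=\cD\vee\cB'$. If $\cB$ is nondegenerate, then $d(\cD)d(\cD')=d(\cB)$~\cite[\S3]{DGNO10}.
\item\label{B:free} A symmetric fusion category without nontrivial Tannakian subcategories is $\Vect$ or $\sVec$~\cite{De02}. If $\cB'=\sVec$, with nontrivial simple object $\psi$, then $\psi\otimes X\not\cong X$ for all simple $X$~\cite[Prop.~2.6]{ENO11}.
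\item\label{B:Vafa} The eigenvalues of $c_{Y,X}c_{X,Y}$ are roots of unity~\cite{Et02}.
\end{enumerate}

\begin{definition}[Almost simple category]
A braided fusion category $\cB$ is \emph{almost simple} if it is not pointed, $\cB'$ is $\Vect$ or $\sVec$, and every proper fusion subcategory is contained in $\cB'$.
\end{definition}

All invertible objects of an almost simple category lie in $\cB'$.

\subsection{\'Etale algebras}

An algebra $A$ in $\cB$ is \emph{\'etale} if it is commutative and separable, and \emph{connected} if $\Hom(\one,A)=\CC$. For connected \'etale $A$, the $A$-modules form a fusion category $\cB_A$, and the local modules form a braided fusion subcategory $\cB_A^0$.

\begin{enumerate}[label=\textup{(E\arabic*)}]
\item\label{E:dim} The dimension of a module in $\cB$ is $d(A)$ times its dimension in $\cB_A$, and $d(\cB_A)=d(\cB)/d(A)$. A free module $A\otimes X$ is local if and only if $X$ centralizes $A$. Connected \'etale algebras in $\cB_A^0$ are the connected \'etale algebras in $\cB$ containing $A$, and they have the same local modules in both categories. If $\cB$ is nondegenerate, so is $\cB_A^0$, and $d(\cB_A^0)=d(\cB)/d(A)^2$~\cite[\S3]{DMNO13}.
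\item\label{E:deq} If $A$ is the regular algebra of $\Rep G\subseteq\cB$, then $\cB_A$ is a graded extension of $\cB_A^0$, and $\cB$ is its $G$-equivariantization~\cite[\S4.4]{DGNO10}.
\item\label{E:DNO} Let $A$ be connected \'etale in $\cB_1\boxtimes\cB_2$, and let $A_i$ be its largest subobject in $\cB_i$. Then $A_i$ is connected \'etale. There are fusion subcategories $\cD_i\subseteq(\cB_i)^0_{A_i}$ and a braided equivalence $\varphi\colon\cD_1\to\cD_2^{\rev}$ such that $A$ is the associated algebra $\bigoplus_{M\in\Irr\cD_1}M^*\boxtimes\varphi(M)$~\cite[Thm.~3.6]{DNO13}.
\item\label{E:CST} An algebra in a fusion category with no nonzero nilpotent ideal has a semisimple category of modules and is a product of simple algebras~\cite{CST25}. It is therefore separable~\cite[\S2]{DMNO13}.
\end{enumerate}

\begin{lemma}\label{lem:Section}
Let $C$ be a commutative algebra in $\cB$ such that the ring $\Hom(\one,C)$ is local, and let $A$ be its quotient by the largest nilpotent ideal. Then $A$ is connected \'etale, and $C\to A$ has exactly one section that is an algebra morphism.
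\end{lemma}

\begin{proof}
By \ref{E:CST}, $A$ is \'etale. The ring $\Hom(\one,A)$ is a reduced quotient of $\Hom(\one,C)$, hence equals $\CC$. We lift the section through successive square-zero ideals $M$. Since $\cB$ is semisimple, the obstruction is a class in the Hochschild cohomology $HH^2(A,M)$, which vanishes by separability. Two lifts differ by a derivation $A\to M$. By separability it is the commutator with a morphism $\one\to M$, and this is zero by commutativity.
\end{proof}

\subsection{Braid groups and linear groups}

For objects $Y_1,\dots,Y_r$ and $m\in\mathbb{N}^r$, put $Y^m:=Y_1^{\otimes m_1}\otimes\dots\otimes Y_r^{\otimes m_r}$. It carries an action of the group $\Br_m$ of braids on $\sum_am_a$ strands that preserve the colors $1,\dots,r$. We say that a statement holds \emph{for large $m$} if it holds whenever all $m_a$ exceed some constant.

\begin{definition}[Totally bounded category]
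A braided fusion category is \emph{totally bounded} if, for all objects $X,Z$ and all $n$, every Galois conjugate of the representation $\Hom(X^{\otimes n},Z)$ of $\Br_n$ has bounded image.
\end{definition}

Property~F implies total boundedness. A bounded representation is unitarizable, and so its restriction to any subgroup is semisimple.

\begin{theorem}[{\cite[Thm.~1.4]{GT05}}]\label{thm:GT}
Let $\dim W\geq7$, and let $\mathcal G$ be $\mathrm{GL}(W)$, $\mathrm{O}(W)$ or $\mathrm{Sp}(W)$. If a closed reductive subgroup $G\subseteq\mathcal G$ has the same invariants as $\mathcal G$ in $W^{\otimes4}\otimes W^{*\otimes4}$, then $G\supseteq[\mathcal G,\mathcal G]$.
\end{theorem}

\begin{theorem}[{\cite[Thm.~1.1]{EG18}}]\label{thm:EG}
Let $W$ be an irreducible local system on a smooth connected quasi-projective complex variety $U$, with determinant of finite order and quasi-unipotent monodromy at infinity. If $H^1(U,\End^0W)=0$, where $\End^0$ denotes trace-free endomorphisms, then $W$ is defined over the ring of integers of a number field.
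\end{theorem}

The hypothesis in~\cite{EG18} is weaker: it only asks for the vanishing of the intersection cohomology subspace of $H^1(U,\End^0W)$.

\section{Braided symmetric algebras}\label{sec:Sym}

In this section $\cE$ is any braided fusion category. Graded algebras and modules are ind-objects of $\cE$. For a commutative algebra $P$, the ring $P^{\inv}:=\Hom(\one,P)$ acts on every $P$-module $M$. We call $M$ \emph{finite} over a ring if each $\Hom(Z,M)$, $Z\in\Irr\cE$, is a finitely generated module. Note that the functors $\Hom(Z,-)$ are exact.

\subsection{Finiteness over the invariants}

\begin{proposition}\label{prop:Noether}
Let $P=\bigoplus_{n\geq0}P_n$ be a commutative graded algebra with $P_0=\one$, generated by an object $P_1\in\cE$. Then $P^{\inv}$ is a finitely generated $\CC$-algebra, and $P$ is finite over it.
\end{proposition}

\begin{proof}
It suffices to show that the ideal generated by the invariants of positive degree contains some $P_n$. Indeed, this ideal is then generated by finitely many homogeneous invariants, and both assertions follow by induction on the degree.

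Suppose it does not. Enlarge it to a graded ideal maximal among those containing no $P_n$, and pass to the quotient. We may then assume that $P_n\neq0$ and $\Hom(\one,P_n)=0$ for all $n>0$, and that every nonzero graded ideal contains $P_n$ for large $n$. Consider the category of graded $P$-modules modulo sums of modules of finite length. In this quotient category the shifts $P(n)$ are simple objects.

Assume first that they are pairwise non-isomorphic. Choose $X\in\Irr\cE$ with nonzero morphisms $g_i\colon X\to P_{n_i}$, where $n_1<n_2<\cdots$, and fix $k$. The map $X\otimes P\to\bigoplus_{i\leq k}P(n_i)$ is an epimorphism in the quotient category, so it is surjective in large degrees. Tensoring with $X$ and iterating, the same holds for
\[
X^{\otimes k}\otimes P\longrightarrow\bigoplus_{i_1,\dots,i_k\leq k}P(n_{i_1}+\dots+n_{i_k}).
\]
Its components are the multiplications by the products $g_{i_1}\cdots g_{i_k}\colon X^{\otimes k}\to P$, which are therefore linearly independent. By commutativity, $\Br_k$ permutes the $k!$ products with distinct indices through the regular action of the symmetric group $S_k$. Hence every irreducible representation of $S_k$ occurs in some $\Hom(X^{\otimes k},Z)$ with $Z$ simple, and has dimension at most $d(X)^k$. There are at most $2^k$ such representations, so $k!\leq2^kd(X)^{2k}$. This is false for large $k$.

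Therefore $P\cong P(n)$ in the quotient category for some $n>0$. As $P$ has no nonzero ideal of finite length, this isomorphism is given by a module map $z\colon P_{\geq l}\to P$ of degree $n$ that is bijective in large degrees. For large $j$, put $Q:=P_{jn}$, and define a product on $Q$ as the multiplication $Q\otimes Q\to P_{2jn}$ followed by $z^{-j}$. It is associative, commutative and surjective. The unital algebra $\one\oplus Q$ is connected, so by Lemma~\ref{lem:Section} it is simple modulo a nilpotent ideal. Its proper ideal $Q$ is thus nilpotent, which contradicts $Q^2=Q\neq0$.
\end{proof}

\subsection{Local structure}

Fix $Y_1,\dots,Y_r\in\cE$ and put $Y:=\bigoplus_aY_a$. Let $T$ be the tensor algebra of $Y$, and let $J$ be the ideal generated by the image of $1-c_{Y,Y}$. The \emph{braided symmetric algebra} $S:=T/J$ is commutative and $\mathbb{N}^r$-graded, with $S_m=H_0(\Br_m,Y^m)$. Put $R:=S^{\inv}$.

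For a maximal ideal $\fp$ of $R$, the algebra $S/\fp^kS$ has finite length by Proposition~\ref{prop:Noether}, and its ring of invariants is $R/\fp^k$. Lemma~\ref{lem:Section} provides a connected \'etale quotient $A_\fp$, independent of $k$ and generated by morphisms $f_a\colon Y_a\to A_\fp$. We call $\fp$ \emph{generic} if all $f_a$ are nonzero.

\begin{lemma}\label{lem:Support}
Let $M$ be an $\mathbb{N}^r$-graded $S$-module, finite over $R$, whose completion at every generic $\fp$ is zero. Then $M_m=0$ for large $m$.
\end{lemma}

\begin{proof}
Let $\fa\subseteq R$ be the annihilator of $M$. No maximal ideal $\fp\supseteq\fa$ is generic. An invariant of degree $(n,\dots,n)$, with $n>0$, therefore vanishes in all the corresponding $A_\fp$, and is nilpotent modulo $\fa$ by the Nullstellensatz. Proposition~\ref{prop:Noether} applies to $\bigoplus_n(S/\fa S)_{(n,\dots,n)}$ and shows that this algebra has finite length. Thus $S_{(n,\dots,n)}M=0$ for some $n$. Since $M$ is generated in finitely many degrees, the assertion follows.
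\end{proof}

For the rest of the section we assume the following hypothesis.
\begin{enumerate}[label=\textup{(H)}]
\item\label{H} For every generic $\fp$ and every $a$, one has $\Hom(Y_a,A_\fp)=\CC f_a$, and $\Hom(Y_a,M)=0$ for each simple local $A_\fp$-module $M\not\cong A_\fp$.
\end{enumerate}
Put $O:=\CC[x_1,\dots,x_r]$ and $\fn:=(x_1-1,\dots,x_r-1)$. Let $\theta_\fp\colon S\to A_\fp\otimes O$ be the graded algebra morphism equal to $f_a\otimes x_a$ on $Y_a$.

\begin{lemma}\label{lem:Local}
If $\fp$ is generic, then $\theta_\fp$ induces isomorphisms $S/\fp^kS\cong A_\fp\otimes O/\fn^k$ for all $k$.
\end{lemma}

\begin{proof}
Write $A:=A_\fp$ and $C:=S/\fp^kS$. The section of Lemma~\ref{lem:Section} makes $C$ a local $A$-module. Its $A$-isotypic component is the subalgebra $A\otimes R/\fp^k$. By \ref{H}, this subalgebra contains the image of $Y$, so it equals $C$. Moreover, $Y_a$ maps to it by $f_a\otimes\rho_a$, with $\rho_a\equiv1$ modulo $\fp$. Hence $S\to C$ factors through $S\to A\otimes O/\fn^k$.

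Conversely, $\theta_\fp(\fp)\subseteq\fn$. We therefore get a morphism $C\to A\otimes O/\fn^k$, which is injective by the previous paragraph. By uniqueness of sections its image contains $A\otimes1$. It then contains every $A\otimes x_a$, because $f_a\neq0$. So it is surjective.
\end{proof}

\subsection{Stable homology in degrees zero and one}

Put $K_n:=S\otimes Y^{\otimes n}\otimes S$. Define $\partial_i^L\colon K_n\to K_{n-1}$ by moving the $i$-th factor $Y$ to the left with the braiding $c$ and multiplying it into $S$. Define $\partial_i^R$ in the same way on the right, again using $c$. Commutativity of $S$ gives $\partial_i^\epsilon\partial_j^\eta=\partial_{j-1}^\eta\partial_i^\epsilon$ for $i<j$ and $\epsilon,\eta\in\{L,R\}$. Hence
\[
\delta:=\sum_i(-1)^{i-1}(\partial_i^L-\partial_i^R)
\]
makes $K$ a complex of $S$-bimodules. Let
\[
\cH:=\bigoplus_nH_1(\Br_n,Y^{\otimes n})=\bigoplus_mH_1(\Br_m,Y^m),
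\]
a $T$-bimodule by juxtaposition of strands.

\begin{lemma}\label{lem:Embed}
There is a natural embedding of bimodules $\cH\hookrightarrow H_2(K)$. The left and right actions of $R$ on $\cH$ coincide, and $\cH$ is finite over $R$.
\end{lemma}

\begin{proof}
We compute $\cH$ from the Artin presentation. The $1$-chains form $Q:=T\otimes Y^{\otimes2}\otimes T$, and the boundary $\partial\colon Q\to T$ applies $1-c$ in the middle and multiplies. Its image is $J$. The commutation relations contribute the boundaries $\partial(q)q'-q\,\partial(q')$. Let $\overline Q$ be the quotient of $Q$ by these, and let $\Pi:=\ker(\overline Q\to J)$. Then
\[
J\Pi=0,\qquad J\overline Q=\overline QJ,\qquad \overline Q/J\overline Q=K_2.
\]
Every left $T$-module $M$ has the projective resolution $0\to T\otimes Y\otimes M\to T\otimes M\to M\to0$. Hence $J$ is projective, and $\Pi$ has a complement $J'$ in $\overline Q$ as a left module. As $J\overline Q\subseteq J'$, the map $\Pi\to K_2$ is injective. The composite $Q\to K_2\to K_1$ is $\partial$ followed by the derivation $T\to S\otimes Y\otimes S$ that is the identity on $Y$. Thus $\Pi\subseteq\ker\delta$.

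Let $e_1,e_2$ denote the two positions of $Y^{\otimes2}$ in $Y^{\otimes3}$. The relation $\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2$ contributes the subbimodule of boundaries generated by the image of
\[
e_2(1-\sigma_1+\sigma_1\sigma_2)-e_1(1-\sigma_2+\sigma_2\sigma_1).
\]
In $K_2$ this is exactly $\delta(K_3)$. Therefore $\cH=\Pi/\delta(K_3)\subseteq H_2(K)$.

Lift a homogeneous element of $R$ to a morphism $\one\to Y^{\otimes k}$. Left and right multiplication by it differ by conjugation with the braid $c_{Y^{\otimes k},Y^{\otimes n}}$, which acts trivially on group homology. Finally, $K_2$ is finite over the Noetherian ring $R\otimes R$.
\end{proof}

Let $K^O$ and $\cH^O$ be the corresponding objects for the vector space $\CC^r$ with basis $x_1,\dots,x_r$ and the flip as braiding. Thus $\cH^O_m=H_1(\Br_m,\CC)$. Fix a generic $\fp$ and write $A:=A_\fp$. Applying the maps $f_a\otimes x_a$ and multiplying all factors $A$ gives a chain map $\kappa\colon K\to A\otimes K^O$. Under Lemma~\ref{lem:Embed} it restricts to the map $\cH\to A\otimes\cH^O$ induced by the $\Br_m$-invariant products
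\[
f^m\colon Y^m\longrightarrow A.
\]
Setting $x_a=1$ in both outer factors, we obtain a chain map
\[
\overline\kappa\colon A\otimes Y^{\otimes\bullet}\otimes A\longrightarrow A\otimes(\CC^r)^{\otimes\bullet},
\]
whose target has zero differential.

\begin{lemma}\label{lem:Acyclic}
The map $\overline\kappa$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
For $A$-bimodules $P$ and $Q$, let $P\odot Q$ be the largest quotient of $P\otimes Q$ that equalizes each of the following two pairs of maps from $P\otimes A\otimes Q$:
\begin{itemize}
\item the left action on $Q$, and $c_{P,A}$ followed by the left action on $P$;
\item the right action on $P$, and $c_{A,Q}$ followed by the right action on $Q$.
\end{itemize}
Since $A$ is commutative, the outer actions descend, and $\odot$ is a monoidal structure with unit $A\otimes A$. It is exact because the category of bimodules is semisimple. For free bimodules,
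\[
(A\otimes X\otimes A)\odot(A\otimes X'\otimes A)=A\otimes X\otimes X'\otimes A.
\]
The source of $\overline\kappa$ is therefore the $\odot$-tensor algebra of $\widehat Y:=A\otimes Y\otimes A$. Its differential is the graded derivation extending $g:=\partial_1^L-\partial_1^R\colon\widehat Y\to A\otimes A$.

Write $A\otimes A=e\oplus e'$, where $e'$ is the kernel of the multiplication and $e\cong A$. Being complementary summands of the unit, $e$ and $e'$ are orthogonal idempotents for $\odot$. The image of $g$ is $e'$, because $Y$ generates $A$. Hence $\widehat Y\cong e'\oplus N$ with $N:=\ker g$.

The tensor algebra $U$ of the summand $e'$ is the complex $e\oplus e'\leftarrow e'\leftarrow e'\leftarrow\cdots$. Its differentials are alternately the identity of $e'$ and zero, so its homology is $e$, in degree $0$. The tensor algebra of $\widehat Y$ is the direct sum of the complexes $U\odot N\odot U\odot\dots\odot N\odot U$. By the K\"unneth formula, its projection onto the tensor algebra of $e\odot N\odot e=e\odot\widehat Y\odot e$, with degree zero term $e$, is a quasi-isomorphism.

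Finally, $e\odot Q$ is the quotient of $Q$ on which the two actions are identified through $c_{A,Q}$, and $Q\odot e$ is the quotient on which they are identified through $c_{Q,A}$. Thus $e\odot\widehat Y\odot e$ is the largest local quotient of the module $A\otimes Y$. By \ref{H} this is $A\otimes\CC^r$, and the projection is $\overline\kappa$.
\end{proof}

\begin{theorem}\label{thm:Stable}
Assume \ref{H}. For large $m$ and every $Z\in\cE$, the representation $U:=\Hom(Y^m,Z)$ of $\Br_m$ has the following properties:
\begin{enumerate}
\item Its invariants are spanned by the composites of $f^m\colon Y^m\to A_\fp$ with morphisms $A_\fp\to Z$, where $\fp$ is generic.
\item The map $H^1(\Br_m,U^{\Br_m})\to H^1(\Br_m,U)$ is surjective.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cK_0\subseteq S$ be the intersection of the kernels of the maps $\theta_\fp$, for generic $\fp$. Let $\cK_1\subseteq\cH$ be the intersection of the kernels of the maps $\cH\to A_\fp\otimes\cH^O$. Both are graded $S$-modules, finite over $R$. By Lemma~\ref{lem:Local}, the completion of $\cK_0$ at a generic $\fp$ is zero.

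We show the same for $\cK_1$. By Lemma~\ref{lem:Local}, the completion $\Lambda$ of $R\otimes R$ at $(\fp,\fp)$ is also the completion of $O\otimes O$ at $(\fn,\fn)$. After completing and applying $\Hom(Z,-)$, the map $\kappa$ becomes a map of nonnegatively graded complexes of finite free $\Lambda$-modules, with reduction $\overline\kappa$. By Lemma~\ref{lem:Acyclic} and Nakayama's lemma, it is a quasi-isomorphism. The submodule $\cK_1\subseteq H_2(K)$ is killed by $\kappa$, and completion is flat. Hence $\cK_1\otimes_{R\otimes R}\Lambda=0$. This is the completion of $\cK_1$ at $\fp$, since the two actions of $R$ coincide.

By Lemma~\ref{lem:Support}, both modules vanish in degree $m$ for large $m$. Thus, for $i=0,1$, the maps $f^m$ embed $H_i(\Br_m,Y^m)$ in a finite direct sum of objects $H_i(\Br_m,\CC)\otimes A_\fp$. Applying the exact functor $\Hom(-,Z)$ gives (i) and (ii).
\end{proof}

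\section{\'Etale algebras in products of almost simple categories}\label{sec:Etale}

\subsection{Algebras in a single factor}

\begin{lemma}\label{lem:Jordan}
Let $A$ be a connected \'etale algebra in an almost simple category $\cB$. If every simple object of $\cB$ occurs in some local $A$-module, then $A=\one$.
\end{lemma}

\begin{proof}
Embed $\cB$ and $\cB^{\rev}$ in $\cZ(\cB)$. They centralize each other and intersect in $\cB'$, which has no nontrivial connected \'etale algebra. Hence $X\mapsto A\otimes X$ is a fully faithful braided functor $\cB^{\rev}\to\cZ(\cB)_A^0$, and $\cB_A^0$ centralizes its image. By \ref{B:cent} and \ref{E:dim}, $d(\cB_A^0)\leq d(\cB)/d(A)^2$. With dimensions and multiplicities taken in $\cB$, this reads
\[
\sum_{X,X'\in\Irr\cB}\ \sum_{M\in\Irr\cB_A^0}[M:X]\,[M:X']\,d(X)d(X')\leq\sum_{X\in\Irr\cB}d(X)^2.
\]
By hypothesis, the terms with $X=X'$ already reach the right-hand side. So the other terms vanish, and $M=A$ has no simple summand other than $\one$.
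\end{proof}

\subsection{The classification}

Let $\cB_1,\dots,\cB_s$ be almost simple categories, either all nondegenerate or all with M\"uger center $\sVec$, and put $\cE:=\cB_1\boxtimes\dots\boxtimes\cB_s$. Let $\psi_i$ generate $\cB_i'$, with $\psi_i=\one$ in the nondegenerate case. The products of an even number of the $\psi_i$ span a Tannakian subcategory of $\cE'$. Let $F$ be its regular algebra.

For $I\subseteq\{1,\dots,s\}$, let $\cE_I$ be the product of the factors indexed by $I$, and let $A_I$ be the largest subobject of $A$ in $\cE_I$. A connected \'etale algebra in $\cE_I'$ that contains $F_I$ equals $F_I$, since an odd product of fermions has self-braiding $-1$.

A \emph{diagonal algebra} for the pair $\{i,j\}$ is an algebra $L=\bigoplus_{M\in\Irr\cB_i}M^*\boxtimes\varphi(M)$, where $\varphi\colon\cB_i\to\cB_j^{\rev}$ is a braided equivalence. The free modules $L\otimes(X\boxtimes\one)$, for $X\in\Irr\cB_i$, are simple and distinct. By \ref{E:dim} they exhaust the simple $L$-modules, and the local ones are $L$ and $L\otimes\psi_i$.

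\begin{proposition}\label{prop:Pairs}
Let $A\supseteq F$ be a connected \'etale algebra in $\cE$. Suppose that, for each $i$, every simple object of $\cB_i$ is the $i$-th factor of a simple summand of $A$. Then:
\begin{enumerate}
\item There are a partition of $\{1,\dots,s\}$ into pairs $p$ and diagonal algebras $L_p$ such that $A\cong(\boxtimes_pL_p)\otimes F_{I_0}$, where $I_0$ contains one index from each pair.
\item The object $A$ is multiplicity-free and has no simple summand in common with another simple local $A$-module.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Since $A$ is a local $A_{\{i\}}$-module, Lemma~\ref{lem:Jordan} gives $A_{\{i\}}=\one$ for all $i$. We prove by induction on $s$ that any connected \'etale $A\supseteq F$ with this property is generated by $F$ and diagonal algebras for disjoint pairs.

If $A\neq F$, choose $I$ minimal with $A_I\neq F_I$, so that $|I|\geq2$. For $j\in I$, apply \ref{E:DNO} to $A_I$ in $\cB_j\boxtimes\cE_{I\setminus j}$. It gives $A_I=\bigoplus M^*\boxtimes\varphi(M)$, where $M$ runs over the simple objects of a fusion subcategory $\cD\subseteq\cB_j$, and $\varphi(M)$ is a simple $F_{I\setminus j}$-module of the same dimension as $M$. By \ref{B:free}, $\varphi(M)$ is the free module on any of its simple summands. Therefore every simple summand $\boxtimes_{i\in I}X_i$ of $A_I$ satisfies
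\[
d(X_j)=\prod_{i\in I\setminus j}d(X_i),\qquad\text{for all }j\in I.
\]
If $|I|\geq3$, these equations force all $X_i$ to be invertible. Then $A_I\in\cE_I'$ and $A_I=F_I$, a contradiction. So $I=\{i,j\}$, and for the same reason $\cD$ is not pointed. By almost simplicity, $\cD=\cB_j$ and $\varphi(\cD)=\cB_i$. Thus $L:=A_I$ is a diagonal algebra.

Let $I^c$ be the complement of $I$, and apply \ref{E:DNO} to $\cE_I\boxtimes\cE_{I^c}$. As a module over $L\boxtimes A_{I^c}$, the algebra $A$ has length at most $2$. Length $2$ is possible only if $\psi_i\neq\one$ and there is some $k\in I^c$. In that case $\psi_i\otimes\psi_k\subseteq F$ does not occur in $L\boxtimes A_{I^c}$, so it generates the second summand. Hence $L$, $A_{I^c}$ and $F$ generate $A$, and the induction hypothesis applies to $A_{I^c}$.

Under the hypothesis of the proposition every index belongs to a pair, since $\cB_i$ is not pointed. Put $L:=\boxtimes_pL_p$. As $F_p\subseteq L_p$, multiplication maps $L\otimes F_{I_0}$ onto $A$. The source is connected \'etale, hence simple, so this map is an isomorphism.

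(ii) The simple local $L$-modules are the objects $L\otimes\tau$, for $\tau\in\Irr\cE_{I_0}'$. They are multiplicity-free and have no summands in common. Indeed, the factors outside $I_0$ of a summand determine the summand of $L$ it comes from, and then $\tau$ is determined by \ref{B:free}. A simple local $A$-module contains some $L\otimes\tau$, and so equals $A\otimes\tau$. This is $A$, which is the sum of the $L\otimes\tau$ with $\tau$ even, or else the sum of those with $\tau$ odd.
\end{proof}

\section{Density, integrality and the main theorem}\label{sec:Main}

\subsection{Braid group representations of almost simple categories}

Let $\cB$ be almost simple, with simple objects $X_1,\dots,X_r$. For $Z\in\Irr\cB$, put $V_m(Z):=\Hom(X^m,Z)$. If $\cB$ is nondegenerate, let $\Gamma_m:=\Br_m$. Otherwise, let $\Gamma_m$ be the subgroup of braids that permute the strands of each color evenly. In both cases $\Gamma_m$ contains the pure braid group.

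\begin{theorem}\label{thm:Moments}
Fix $t\geq1$. For large $m$ and every $Z\in\Irr\cB$, put $V:=V_m(Z)$ and $U:=V^{\otimes t}\otimes V^{*\otimes t}$. Then:
\begin{enumerate}
\item The space $U^{\Gamma_m}$ is spanned by tensors $\bigotimes_pb_p$, where $p$ runs over a partition of the $2t$ factors into pairs and $b_p$ is a $\Gamma_m$-invariant in the two factors of $p$. Its dimension is bounded independently of $m$.
\item If $U_0$ is a direct summand of $U$ without invariants, then $H^1(\Gamma_m,U_0)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cB^{\op}$ be the opposite category, with the same tensor product and with braiding given by $c^{-1}$. It is almost simple, and $\Hom_{\cB^{\op}}(X^m,Z)=V^*$ as a representation. Put
\[
\cE:=\cB^{\boxtimes t}\boxtimes(\cB^{\op})^{\boxtimes t},
\]
and use the notation of Section~\ref{sec:Etale}. A character $\chi$ of $\Br_m/\Gamma_m$ is the product, over the colors $a$, of the $\eta_a$-th power of the sign of the permutation of that color. Here $\eta_a\in\{0,1\}$, and $\eta=0$ if $\cB$ is nondegenerate. Set
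\[
Y_a:=X_a^{\boxtimes2t}\otimes\psi_1^{\eta_a},\qquad \widetilde Z:=Z^{\boxtimes2t}\otimes\psi_1^{\sum_a\eta_am_a}.
\]
Then $\Hom_\cE(Y^m,\widetilde Z)\cong U\otimes\chi$ as representations of $\Br_m$.

We apply Theorem~\ref{thm:Stable} to the objects $F\otimes Y_a$ of the braided category $\cE_F=\cE_F^0$. A generic quotient $A_\fp$ is a connected \'etale algebra $A\supseteq F$ in $\cE$ that contains every $Y_a$. It also contains every $Y_a\otimes\psi_1\otimes\psi_2$, so Proposition~\ref{prop:Pairs} applies to it. Part (ii) of that proposition is hypothesis \ref{H}. Moreover, $\Hom(Y^m,\widetilde Z)$ is a direct summand of $\Hom_{\cE_F}(F\otimes Y^m,F\otimes\widetilde Z)$. So the conclusions of Theorem~\ref{thm:Stable} hold for $U\otimes\chi$. There are finitely many $\eta$, and we take $m$ large for all of them.

(i) We have $U^{\Gamma_m}=\bigoplus_\chi(U\otimes\chi)^{\Br_m}$, and each summand is spanned by composites $Y^m\to A\to\widetilde Z$ as above. Write $A=L\otimes F_{I_0}$, with $L=\boxtimes_pL_p$. The simple object $Y_a$ maps into a single summand $L\otimes\tau_a$. This map is an external product of maps indexed by the pairs $p$, since $A$ is multiplicity-free. The same is true of a morphism $A\to\widetilde Z$. The multiplication of $L$ is performed separately in each pair, and that of $F_{I_0}$ consists of isomorphisms between invertible objects, which are again external products. Hence the composite has the form $\bigotimes_pb_p$.

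Each $L_p$ is commutative, and each $\psi_i$ is transparent with self-braiding $\pm1$. Thus $\Br_m$ acts on $b_p$ by a character trivial on $\Gamma_m$. Finally, there are only finitely many braided equivalences between two braided fusion categories, by Ocneanu rigidity~\cite{ENO05}. So there are finitely many algebras $A$, and each contributes at most one dimension for each $\chi$.

(ii) We have $H^1(\Gamma_m,U)=\bigoplus_\chi H^1(\Br_m,U\otimes\chi)$. By Theorem~\ref{thm:Stable}(ii), this space is the image of $H^1(\Gamma_m,U^{\Gamma_m})$. The projection $U\to U_0$ kills $U^{\Gamma_m}$ and is surjective on $H^1$.
\end{proof}

\begin{corollary}\label{cor:Dense}
For large $m$, every irreducible direct summand $W$ of the $\Gamma_m$-module $V_m(Z)$ has the following properties:
\begin{enumerate}
\item If $\dim W\geq7$, the Zariski closure of the image of $\Gamma_m$ contains $\mathrm{SL}(W)$, $\mathrm{SO}(W)$ or $\mathrm{Sp}(W)$.
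\item $H^1(\Gamma_m,\End^0W)=0$, and $W$ is defined over the ring of integers of a number field.
\end{enumerate}
If the modules $V_m(Z)$ are semisimple, there are such summands of arbitrarily large dimension.
\end{corollary}

\begin{proof}
(i) The closure is reductive, since $W$ is irreducible. Let $\mathcal G$ be the isometry group of the invariant bilinear form on $W$, if there is one, and let $\mathcal G:=\mathrm{GL}(W)$ otherwise. By Schur's lemma, all $\Gamma_m$-invariants in $W\otimes W$, $W\otimes W^*$ and $W^*\otimes W^*$ are $\mathcal G$-invariant. By Theorem~\ref{thm:Moments}(i) with $t=4$, so are all those in $W^{\otimes4}\otimes W^{*\otimes4}$. Theorem~\ref{thm:GT} now applies.

(ii) The vanishing is Theorem~\ref{thm:Moments}(ii) with $t=1$. The group $\Gamma_m$ is the fundamental group of a finite cover of a configuration space of points in $\CC$, and we check the remaining hypotheses of Theorem~\ref{thm:EG}. The pure braid group is generated by conjugates of squared braidings, so $\det W$ has finite order by \ref{B:Vafa}. In the Fulton--MacPherson compactification of the ordered configuration space, the local monodromies are products of commuting full twists on subsets of the strands, and of their inverses. A full twist is a product of commuting squared braidings, so these monodromies are quasi-unipotent by \ref{B:Vafa}. This property is independent of the compactification and of finite \'etale covers~\cite{Ka81}.

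For the last assertion, Theorem~\ref{thm:Moments}(i) with $t=1$ bounds the number of irreducible summands independently of $m$. On the other hand, $\sum_Zd(Z)\dim V_m(Z)=d(X^m)$ tends to infinity, since $\cB$ is not pointed.
\end{proof}

Semisimplicity always holds by~\cite{Go25}, but we only need it for bounded representations.

\subsection{The main theorem}

\begin{proposition}\label{prop:Bounded}
Every totally bounded braided fusion category is weakly group-theoretical.
\end{proposition}

\begin{proof}
Total boundedness passes to fusion subcategories. It also passes to $\cB_A^0$, because $\Hom_A(M^{\otimes_An},N)$ is a subrepresentation of $\Hom(M^{\otimes n},N)$. Let $\cB$ be a counterexample for which the integer part of $d(\cB)$ is minimal. We first show that $\cB$ is almost simple. It is not pointed, by \ref{B:wgt}.

Suppose that $\cB$ has a nontrivial Tannakian subcategory, with regular algebra $A$. Then $\cB_A^0$ is weakly group-theoretical by minimality, and so is $\cB$ by \ref{E:deq} and \ref{B:wgt}. Hence there is no such subcategory, and every symmetric subcategory is $\Vect$ or $\sVec$ by \ref{B:free}.

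Suppose that $\cD$ is a proper fusion subcategory not contained in $\cB'$. Then $\cD'$ is also proper, so both are weakly group-theoretical. The same holds for $\cD\vee\cD'$, which is an image of $\cD\boxtimes\cD'$. Its centralizer $\cD'\cap\cD''$ is symmetric, hence generated by an invertible object $\psi$ of order at most $2$. Since $\cD'\supseteq\cB'$, \ref{B:cent} shows that $\cD\vee\cD'$ is the centralizer of $\psi$. This is the neutral component of the grading of $\cB$ given by the squared braiding with $\psi$. Thus $\cB$ is weakly group-theoretical, a contradiction.

So $\cB$ is almost simple. The $\Gamma_m$-module $V_m(Z)$ is a submodule of $\Hom(X^{\otimes n},Z)$, where $X=\bigoplus_aX_a$ and $n=\sum_am_a$. It is therefore semisimple, and all its Galois conjugates are bounded. Corollary~\ref{cor:Dense} provides a summand $W$ with infinite image that is defined over the integers of a number field. In a suitable basis its matrix entries are integers of this field, bounded under every complex embedding. There are only finitely many such numbers, so the image is finite. This is a contradiction.
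\end{proof}

\begin{theorem}\label{thm:Main}
For a fusion category $\cC$ over $\CC$, the following are equivalent:
\begin{enumerate}
\item $\cC$ is weakly group-theoretical.
\item Every Galois conjugate of $\cC$ is unitarizable.
\item The center $\cZ(\cC)$ has Property~F.
\end{enumerate}
If $\cC$ is braided, they are also equivalent to:
\begin{enumerate}[resume]
\item $\cC$ has Property~F.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (i) is preserved by Galois conjugation and by passing to the center. It implies (ii) by~\cite[\S5]{GHR13}, and it implies (iii) and (iv) by~\cite{GN21}.

The center of a unitary fusion category is unitary, with unitary braiding~\cite{Ga14}. Hence either of (ii) and (iii) makes $\cZ(\cC)$ totally bounded. By Proposition~\ref{prop:Bounded} it is weakly group-theoretical, and so is its image $\cC$ under the forgetful functor. If (iv) holds, Proposition~\ref{prop:Bounded} applies to $\cC$ directly.
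\end{proof}

\section{Applications and examples}\label{sec:Apps}

\subsection{The Property F conjecture}

\begin{corollary}\label{cor:PropF}
Let $X$ be an object of a braided fusion category such that every $\Br_n$ acts on $X^{\otimes n}$ through a finite group. Then the fusion subcategory generated by $X$ is weakly group-theoretical, and in particular weakly integral. If $X$ is simple, then $d(X)^2\in\mathbb{Z}$.
\end{corollary}

\begin{proof}
Each object $Y$ of this subcategory is a summand of a sum of tensor powers of $X$. By cabling, the pure braid groups act on the powers of $Y$ through finite groups. Thus the subcategory has Property~F, and Theorem~\ref{thm:Main} applies. Weakly group-theoretical categories are weakly integral, and simple objects of weakly integral categories satisfy $d(X)^2\in\mathbb{Z}$~\cite[Prop.~8.27]{ENO05}.
\end{proof}

\begin{corollary}\label{cor:Equiv}
The following statements are equivalent:
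\begin{enumerate}
\item Every weakly integral fusion category is weakly group-theoretical.
\item Every weakly integral fusion category is unitarizable.
\item The Property~F conjecture holds.
\end{enumerate}
\end{corollary}

\begin{proof}
Weak integrality is preserved by Galois conjugation and by passing to the center. Now apply Theorem~\ref{thm:Main} and Corollary~\ref{cor:PropF}.
\end{proof}

\begin{example}
The Fibonacci category is almost simple and unitary. Corollary~\ref{cor:Dense} recovers, for large numbers of strands, the Zariski density of its braid group representations known from~\cite{FLW02}. Its conjugate, the Yang--Lee category, is not unitarizable. One unitary conjugate is therefore not enough in Theorem~\ref{thm:Main}(ii).
\end{example}

\subsection{Hopf and quasi-Hopf algebras}

A semisimple quasi-Hopf algebra $H$ over $\CC$ is called weakly group-theoretical if $\Rep H$ is. In that case the dimension of every simple $H$-module divides $\dim H$~\cite[Thm.~1.5]{ENO11}. For Hopf algebras this divisibility is Kaplansky's sixth conjecture.

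\begin{corollary}\label{cor:Kac}
A semisimple complex Hopf algebra is weakly group-theoretical if and only if all its Galois conjugates admit the structure of a Kac algebra. In particular, a finite-dimensional Kac algebra whose underlying Hopf algebra is defined over $\mathbb{Q}$ is weakly group-theoretical and satisfies Kaplansky's sixth conjecture.
\end{corollary}

\begin{proof}
The representation category of a Kac algebra is unitary, so Theorem~\ref{thm:Main} gives one implication. The other is proved in~\cite[\S5]{GHR13}. A Hopf algebra defined over $\mathbb{Q}$ is isomorphic to all its conjugates.
\end{proof}

\begin{corollary}\label{cor:Quot}
Let $H$ be a semisimple quasitriangular complex quasi-Hopf algebra with exactly two quasi-Hopf ideals. Then one of the following holds:
\begin{enumerate}
\item $H$ is commutative of prime dimension.
\item $\Rep H\simeq\Rep G$ for a nonabelian finite simple group $G$.
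\item $\Rep H$ is almost simple. In this case Corollary~\ref{cor:Dense} applies, some braid group representation has infinite image, and some Galois conjugate of $\Rep H$ is not unitarizable.
\end{enumerate}
\end{corollary}

\begin{proof}
The annihilator of a fusion subcategory of $\Rep H$ is a quasi-Hopf ideal, and it determines the subcategory. Hence $\Rep H$ has no proper nontrivial fusion subcategory. If it is pointed, (i) holds. If it is symmetric and not pointed, it is Tannakian by \ref{B:free}, and (ii) holds. Otherwise it is nondegenerate and almost simple. The last paragraph of the proof of Proposition~\ref{prop:Bounded} shows that it is not totally bounded. It is then not weakly group-theoretical by~\cite{GN21}, and Theorem~\ref{thm:Main} gives (iii).
\end{proof}

We do not know whether case (iii) occurs. An example would disprove all three statements of Corollary~\ref{cor:Equiv}.

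\end{document}
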